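\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{conj}[theorem]{Conjecture}
\numberwithin{equation}{section}

\def\Q{\mathbf Q}
\def\Z{\mathbf Z}
\def\F{\mathbf F}
\def\C{\mathbf C}
\def\Qbar{\overline{\Q}}
\def\GL{\mathrm{GL}}
\def\Iw{\mathrm{Iw}}
\def\tr{\mathrm{tr}}
\def\Of{\mathcal O}
\def\X{\mathcal X}
\def\B{\mathfrak B}
\def\D{\mathfrak D}
\def\U{\mathfrak U}
\def\V{\mathfrak V}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}
\title{Hecke Fields have Very Small $p$-adic Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Fix a prime $p\ge7$ and a level $N$ prime to $p$. We prove that every eigenform of level $N$ and weight $k$ is defined over an extension of $\Q_p$ of degree $O(2^{\log^*k})$, where $\log^*$ is the iterated logarithm, and that this order of growth is attained. This determines exactly how far Buzzard's bounded degree conjecture is from being true. No hypothesis is placed on the residual representation.
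\end{abstract}

\section{Introduction}

Fix a prime $p$ and an integer $N$ prime to $p$. By an \emph{eigenform} we mean a cusp form $f$ on $\Gamma_1(N)$ over $\Qbar_p$, of weight $k\ge2$, which is an eigenvector for the $T_n$ with $n$ prime to $N$. Let $\Q_p(f)$ be the field generated by its eigenvalues. Its degree is $O(k)$ for reasons of dimension. Over $\Q$ one expects nothing better. Over $\Q_p$, however, computations of Gouv\^ea \cite{Gou} and Buzzard \cite{Buz} showed that Hecke polynomials split almost completely. Buzzard \cite[Question~4.4]{Buz} asked whether the following holds, and Calegari and Emerton \cite[Conj.~1.1]{CE} stated it as a conjecture about the crystalline locus in deformation space.

\begin{conj}[Buzzard]\label{conj}
The degree $[\Q_p(f):\Q_p]$ is bounded in terms of $N$ and $p$.
\end{conj}

As evidence, Calegari and Emerton proved that residually congruent eigenforms are congruent modulo a fixed fractional power of $p$. Kiming, Rustom and Wiese \cite{KRW} related the conjecture to finiteness statements modulo $p^m$, and noted that even the boundedness of the residue degrees was unknown.

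In this paper we find the true order of growth when $p\ge7$. The degrees are unbounded, but each doubling of the degree costs an exponentiation of the weight.

\section{Results}

Let $\log^*k$ be the number of times that $\log$ must be applied to $k$ to obtain a number at most~$1$. We assume throughout that $p\ge7$.

\begin{theorem}\label{upper}
There is a constant $C(N,p)$ such that every eigenform $f$ of level $N$ and weight $k$ satisfies
$$[\Q_p(f):\Q_p]\le C(N,p)\cdot 2^{\log^*k}.$$
\end{theorem}

\begin{theorem}\label{lower}
There is a constant $c(p)>0$ such that, for every $\kappa\ge12$, some eigenform $f$ of level $1$ and weight at most $\kappa$ has a field $\Q_p(f)$ of residue degree at least $c(p)\cdot2^{\log^*\kappa}$.
\end{theorem}

Thus, in every level, the largest degree occurring in weights up to $\kappa$ has exact order $2^{\log^*\kappa}$. A field of degree $d$ over $\Q_p$ has discriminant of valuation at most $d(1+\log_pd)$, so we also obtain the following.

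\begin{cor}
The normalisation of the Hecke algebra on newforms of level $N$ and weight $k$ has discriminant of $p$-adic valuation $O(k\log^*k)$.
\end{cor}

We know of no earlier general improvement on the bound $O(k)$ for the degree. The closest work is the proof by Liu, Truong, Xiao and Zhao \cite{LTXZ1,LTXZ2} of the ghost conjecture of Bergdall and Pollack \cite{BP}, for $p\ge11$ and residual representations which are reducible and very generic at $p$. In that setting it bounds the degree by the multiplicity of a slope. Those multiplicities can be of order $\log k$, so Theorem~\ref{upper} requires us to separate eigenforms of equal slope.

Our method is as follows. The $U_p$-eigenvalues of a given size fall into blocks of bounded length, unless the weight $k$ is $p$-adically very close to a weight $k_0$ whose $p$-new forms have roughly that slope. Suppose this happens, and let $u$ be the eigenvalue divided by $p^{(k_0-2)/2}$. We show that the map
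$$u\longmapsto \frac{u-u^{-1}}{k-k_0}$$
carries the eigenvalues two-to-one onto those in another weight, up to a scalar and a small error. In the new weight the closeness is exponentially weaker. Iterating this \emph{folding} proves Theorem~\ref{upper}, and running it backwards proves Theorem~\ref{lower}.

We do not use the ghost theorem, but we borrow from its circle of ideas. The polynomials $g_\nu$ below are ghost coefficients in the sense of \cite{BP}. The use of coranks in the power basis, the comparison of a leading minor with a ghost coefficient, and ghost duality come from \cite{LTXZ1,LTXZ2}. Lemma~\ref{size} adapts the halo estimate of \cite{LWX}. We prove the versions we need. At $k=k_0$ the folding coordinate is essentially an $\mathcal L$-invariant, and folding is related to the pairing of $\mathcal L$-invariants found by An \cite{An} and by Conti and Gr\"af \cite{CG}. The removal of resonances one scale at a time is modelled on small divisor arguments such as \cite{El}. Our numerical estimates need $p\ge7$, and we prove nothing for $p=2,3,5$.

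\medskip
\emph{Conventions.} We normalise $v(p)=1$, and write $a\equiv b\bmod p^t$ for $v(a-b)\ge t$. Zeros are counted with multiplicity. The valuation of a function on a circle is its Gauss valuation. Implied constants, and the letter $C$, depend only on $p$ and on the rank $q$ introduced below. ``Large'' means larger than such a constant.

\section{The minors of $U_p$}

Let $L/\Q_p$ be finite with integers $\Of$. Let $K=\GL_2(\Z_p)$, let $\Iw\subset K$ consist of the matrices $\mat abcd$ with $p\mid c$, and put $w=\mat01p0$. A \emph{Hecke module} is a finitely generated right module $Q$ over the abstract group ring $\Of[K]$, with an $\Of$-linear involution $\xi\mapsto\xi w$ such that $(\xi\gamma)w=(\xi w)(w^{-1}\gamma w)$ for $\gamma\in\Iw$. It is \emph{free of rank $q$} if it is so over $\Of[K]$, and has an $\Of[\Iw]$-basis which $w$ permutes without fixed points. That basis has $r=(p+1)q$ elements.

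For $x\ge1$ let $V_x$ be the space of polynomials over $L$ of degree less than $x$, with the action $(f|\gamma)(z)=(cz+d)^{x-1}f(\gamma z)$. Put $S_x=\mathrm{Hom}_{\Iw}(Q,V_x)$ and $S_x^K=\mathrm{Hom}_K(Q,V_x)$. For $g\in K$ write $(\phi|g)(\xi)=\phi(\xi g^{-1})|g$, and define
$$(W\phi)(\xi)=\phi(\xi w)|w,\qquad \tr\,\phi=\sum_{g\in\Iw\backslash K}\phi|g .$$
Then $W^2=p^{x-1}$. Let $T=\tr\circ W$ on $S_x^K$, and $U=W\circ\tr-W$ on $S_x$.

The next lemma, in the spirit of \cite{EP}, is the reason that residual representations play no role.

\begin{lemma}\label{cover}
Let $\chi$ be a character modulo $N$. There are a field $L$ containing the values of $\chi$, a root of unity $\zeta\in L$, and a free Hecke module with the following property. For every $x$, the characteristic polynomial of $\zeta T_p$ on $S_{x+1}(N,\chi)$ divides that of $T$. If $N=1$ we may take $L=\Q_p$ and $\zeta=1$.
\end{lemma}

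\begin{proof}
Let $\Gamma\subset\GL_2^+(\Z[1/p])$ be defined by $N\mid c$. Let $\Delta=\mathrm{Div}^0(\mathbf P^1(\Q))\otimes\Of$, viewed as a right $\Gamma$-module and twisted by the nebentypus. Twist further by a root of unity raised to the power $v(\det)$, so that the scalar $p$ acts trivially. Since $\GL_2(\Q_p)=\Gamma K$, we have
$$Q_0:=\Delta\otimes_{\Of[\Gamma]}\Of[\GL_2(\Q_p)]=\Delta\otimes_{\Of[\Gamma_0(N)]}\Of[K].$$
This is a Hecke module, finitely generated by Manin symbols. Its space $S^K_x$ consists of the modular symbols of weight $x+1$, so $Q_0$ has the required property by the Eichler--Shimura isomorphism. It remains to write $Q_0$ as a quotient of a free Hecke module.

Choose a surjection $\pi:P\to Q_0$ with $P$ finite free over $\Of[K]$, and an $\Of[\Iw]$-basis $(b_i)$ of $P$. Let $Q$ be free over $\Of[\Iw]$ on symbols $b_i,b_i'$ which $w$ exchanges, and send these to $\pi(b_i)$ and $\pi(b_i)w$. Choose $c_i\in P$ with $\pi(c_i)=\pi(b_i)w$. Then $Q=P\oplus P'$, where $P'$ has basis $(b_i'-c_i)$ and maps to zero. As $P'\simeq P$ over $\Iw$, we may transport the $K$-action of $P$ to $P'$.
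\end{proof}

From now on $Q$ is free, and its basis identifies $S_x$ with $V_x^r$. Then $U$ is an $r\times r$ matrix, independent of $x$, whose entries are $\Of$-linear combinations of integral matrices $\gamma$ with $p\mid a$, $p\mid c$ and $p\nmid d$. Fix a class $x_0$ modulo $p-1$, and let $\X$ be the set of positive integers in it. We call the elements of $\X$ \emph{weights}, so that the weight $x$ corresponds to $k=x+1$. For $\sigma\in\C_p$ with $v(\sigma)\ge-1/2$, let such a $\gamma$ act on power series by
$$f|\gamma=\omega(d)^{x_0-1}\langle d\rangle^{\sigma-1}(1+cz/d)^{\sigma-1}f(\gamma z),$$
where $\omega$ is the Teichm\"uller character and $d=\omega(d)\langle d\rangle$. This defines an operator $U(\sigma)$.

An \emph{index} is a pair $i=(j,b)$ with $j\ge0$ and $1\le b\le r$. It labels the vector $z^j/j!$ in the $b$th summand. We call $j$ its \emph{degree} and $2j+1$ its \emph{position}. For a finite set $I$ of indices, let $\|I\|$ be the sum of the degrees. Let $I_n$ be the set of indices of degree less than $n$. Write $D_{I,J}(\sigma)$ for the minor of $U(\sigma)$ with rows $I$ and columns $J$, and $D_I=D_{I,I}$. We study
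$$F(\sigma,X)=\det(1-XU(\sigma))=\sum_ID_I(\sigma)(-X)^{|I|},$$
which converges by Lemma~\ref{size} below.

\begin{lemma}\label{classical}
For a weight $x$ we have
$$F(x,X)=(1-p^{x-1}X^2)^{(p-1)qx/2}\det(1-TX+p^xX^2)\,F^\sharp(X),$$
where the zeros of $F^\sharp$ have $v(X)\le-x$. As a function of two variables, $F$ vanishes to order at least $(p-1)qx/2$ at both points $(x,\pm p^{(1-x)/2})$.
\end{lemma}

\begin{proof}
The subspace $S_x$ is stable under $U(x)$, and on it
$$\det(1-XU)=\det(1+XW)\cdot\det\bigl(1-X\,\tr\,(1+XW)^{-1}W\mid S_x^K\bigr).$$
Both eigenvalues of $W$ have multiplicity $rx/2$, and $\tr=p+1$ on $S^K_x$. This gives the first two factors. In the basis $z^j$ the rows of degree $j$ are divisible by $p^j$, which gives the claim on $F^\sharp$. On each eigenspace of $W$ we have $U=-W$ on the kernel of $\tr$, which has dimension at least $rx/2-qx$. Finally, a determinant vanishes at a point to order at least the corank there.
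\end{proof}

For $1/2\le\theta\le1$, let $v_\theta$ be the Gauss valuation of the disc $v(\sigma)\ge\theta-1$. For $n$ divisible by $p$, put
$$\Lambda_n=\frac{r(p-1)n^2}{2p},\qquad\rho_n=\frac{(p-1)n}{p},$$
and let $a(i)$ be the distance from the degree of $i$ to the set $\{n-1,n\}$.

\begin{lemma}\label{size}
Put $h(j)=j/(p-1)-\theta\lfloor j/p\rfloor$. Then
\begin{equation}\label{general}
v_\theta(D_{I,J})\ge\theta\|I\|-\frac{\|J\|}{p-1}+\min_{J'}\sum_{i\in J'}h(\deg i),
\end{equation}
where $J'$ runs over the sets of size $|J|$ obtained from $J$ by weakly lowering degrees. If $p\mid n$ and $|I|=rn+s$, then
\begin{equation}\label{principal}
v_\theta(D_I)\ge\theta(\Lambda_n+s\rho_n)+\Bigl(\theta-\frac1{p-1}\Bigr)\sum_{i\in I\triangle I_n}a(i).
\end{equation}
\end{lemma}

\begin{proof}
Let $f=\binom{\gamma z}{m}$ and $m'=\lfloor m/p\rfloor$. The function $f$ is integral on $\Z_p$ and lies in $\frac1{m!}\Z_p[[pz]]$. Its Mahler coefficients therefore satisfy
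$$v(c_i)\ge\max\bigl(0,\,i+v(i!)-v(m!)\bigr)\ge\max(0,i-m').$$
Now $f^{(j)}(0)=\sum_{i\ge j}c_i\,[t^i]\log(1+t)^j$, and $[t^i]\log(1+t)^j$ has valuation at least $-(i-j)/(p-1)$. Hence $v(f^{(j)}(0))\ge\theta(j-m')$. The $j$th derivative of $(1+cz/d)^{\sigma-1}$ at $0$ has $v_\theta\ge\theta j$. By Leibniz's rule, the coefficient of $z^j/j!$ in $\binom zm|\gamma$ has $v_\theta\ge\theta(j-m')$.

Also $z^i/i!=\sum_{m\le i}\binom zm[t^i](e^t-1)^m$, with coefficients of valuation at least $-(i-m)/(p-1)$. The Cauchy--Binet formula gives (\ref{general}).

Put $c_\theta=\theta-1/(p-1)$ and $H=|I_n\setminus I|$. Then $\|I\|=\|I_n\|+sn+H+\sum a(i)$. We have $h(j)\ge h(n)$ for $j\ge n$, and $h(j)\le h(n)+c_\theta$ for $j<n$. When $J=I$, each $J'$ omits at most $H$ elements of $I_n$. So $\sum_{J'}h\ge\sum_{I_n}h+sh(n)-Hc_\theta$, and (\ref{principal}) follows.
\end{proof}

For $\nu\ge0$ define
$$g_\nu(\sigma)=\prod_{x\in\X}\bigl(p(\sigma-x)\bigr)^{\max(0,\,\min(\nu-qx,\;pqx-\nu))},\qquad R_\nu=\frac{g_{\nu+1}}{g_\nu},\qquad x_\nu=\frac{2\nu}r,$$
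and let $\X_\nu=\{x\in\X:qx\le\nu<pqx\}$. The function $R_\nu$ has a simple zero at each $x\in\X_\nu$ with $x>x_\nu$, a simple pole at the other $x\in\X_\nu$, and no further zeros or poles. Say that $I$ \emph{displaces} an index $i$ if either $i\in I$ and its position is $>x_\nu$, or $i\notin I$ and its position is $\le x_\nu$. The \emph{span} of $i$ is the closed interval between $x_\nu$ and its position.

\begin{lemma}\label{poles}
The function $D_{I,J}/(g_\nu R_\nu^{|I|-\nu})$ has poles only at $x\in\X_\nu$. The order of the pole at $x$ is at most the number of indices displaced by $I$ whose span contains $x$, plus the corresponding number for $J$.
\end{lemma}

\begin{proof}
On $S_x$ the matrix of $W$ is monomial. Its permutation $\iota$ of $I_x$ reflects positions about $x$. Since $U+W$ has rank $qx$ on the stable subspace $S_x$,
\begin{equation}\label{corank}
\mathrm{ord}_x D_{I,J}\ge\#\{i\in J\cap I_x:\iota(i)\notin I\}-qx .
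\end{equation}
In each pair $\{i,\iota(i)\}$, one member has position $\ge x$ and the other has position $\le x$. Indices outside $I_x$ have position $>x$. So the cardinality in (\ref{corank}) is at least $|J|$, less the numbers of elements of $I$ and of $J$ of position $\ge x$. It is also at least $rx-|I|$, less the numbers of non-elements of $I$ and of $J$ of position $\le x$. Use the first bound if $x>x_\nu$, when the denominator has order $|I|-qx$. Use the second if $x\le x_\nu$, when it has order $pqx-|I|$.
\end{proof}

\begin{lemma}\label{unit}
If $p\mid n$, then $\deg g_{rn}=\Lambda_n$ and $\deg R_{rn}=\rho_n$. Moreover $D_{I_n}/g_{rn}$ has valuation $0$ at every $\sigma$ with $v(\sigma)\ge0$.
\end{lemma}

\begin{proof}
Assume $n>0$. The function $R_{rn}$ has $n$ zeros and $n/p$ poles. The exponent in $g_{rn}$ is piecewise linear in $x$, with breaks at $(p+1)n/p$, $2n$ and $(p+1)n$. These are congruent modulo $p-1$. So the sum of the exponent over any class is its integral divided by $p-1$, namely $\Lambda_n$.

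By Lemmas~\ref{size} and~\ref{poles}, $D_{I_n}/g_{rn}$ is analytic and integral on $v(\sigma)\ge-1/2$. It therefore suffices to prove that the inequality $v(D_{I_n}(n))\ge v(g_{rn}(n))$ is an equality. We do this for all classes at once. Put $e=x_0-n$, and write $d(Q,e)=v(D_{I_n}(n))$.

If $e=0$, the minor is the determinant of $W(\tr-1)$ on $S_n$, so $d(Q,0)=rn(n-1)/2+qn$. If $e\ne0$, consider the two spaces obtained from $S_n$ by twisting the $\Iw$-equivariance by $\omega(d)^e$ and by $\omega(a)^e$. They are exchanged by $W$. They are also exchanged by the standard intertwining operators $H,H'$ of $\GL_2(\F_p)$, which satisfy $H'H=\pm p$. Our minor is $\det(WH)$, and $\det(WH')$ is the minor for the free module $Q\otimes\omega(\det)^{-e}$ and the class $n-e$. Hence
$$d(Q,e)+d(Q\otimes\omega(\det)^{-e},-e)=rn^2.$$
All the inequalities are thus equalities if
$$\sum_{x_0}v(g_{rn}(n))=\frac{(p-2)rn^2}2+d(Q,0)=q\binom{pn}2-q\binom n2.$$
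With $y=x-n$, the exponent in $g_{rn}$ is $q\bigl((pn-y)^+-(p+1)(n-y)^++p(n/p-y)^+\bigr)$. Put $A(t)=\sum_{y=1}^t(t-y)(1+v(y))$. The left side is $q\bigl(A(pn)-(p+1)A(n)+pA(n/p)\bigr)$, and the identity follows from $A(pt)-pA(t)=\binom{pt}2$.
\end{proof}

\section{The characteristic series near a given term}

From now on $v(\sigma)\ge0$. For an interval $\mathcal J$ of length $D$ we have
\begin{equation}\label{sum}
\sum_{x\in\X\cap\mathcal J}v(\sigma-x)\le\frac D{(p-1)^2}+\max_{x\in\X\cap\mathcal J}v(\sigma-x).
\end{equation}
Indeed, if $x_1$ attains the maximum then $v(\sigma-x)\le v(x_1-x)$, and $v(t!)\le t/(p-1)$. (An empty maximum is $0$.) We call
\begin{equation}\label{jump}
\frac{R_i}{R_{i-1}}=\prod_{qx=i}p(\sigma-x)\prod_{pqx=i}p(\sigma-x)\prod_{x=x_i}\bigl(p(\sigma-x)\bigr)^{-2}
\end{equation}
the \emph{jump} at $i$. Each product is over $x\in\X$ and has at most one factor. Counting factors and using (\ref{sum}), we find for $\nu\le\nu'$ that
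\begin{equation}\label{ratio}
v(R_{\nu'}/R_\nu)\ge\tfrac14(x_{\nu'}-x_\nu)-4-2\max_{x\in\X,\ x_\nu<x\le x_{\nu'}}v(\sigma-x),
\end{equation}
because $\frac{p-1}{2p}-\frac2{(p-1)^2}>\frac14$.

\begin{lemma}\label{duality}
Let $m$ be a weight and $\nu_0=rm/2$. At $\sigma=m$ we have
$$v(R_{\nu_0+l-1}R_{\nu_0-l})=m-1\qquad(1\le l\le(p-1)qm/2).$$
Moreover $v(R_{pqm}(m))=pm/(p+1)+O(\log 2m)$ and $v(R_{rm}(m))=m$.
\end{lemma}

\begin{proof}
Let $H$ be the odd function with $H(z)=\sum_{0<y\le z}(1+v(y))$ for $z\ge0$. For $z\ge 0$ we have $H(z)-H(z/p)=\lfloor z\rfloor$ and $H(z)=pz/(p-1)+O(\log(2+z))$. Put $t=(l-\frac12)/(q(p-1))$, and write weights as $m+(p-1)y$. After removing the factor with $y=0$, if present, $R_{\nu_0+l-1}$ and $R_{\nu_0-l}$ have respective valuations
$$H\Bigl(\frac m2\pm t\Bigr)-H\Bigl(\frac1p\Bigl(\frac m2\mp t\Bigr)\Bigr)\mp2H\Bigl(\frac{2t}{p+1}\Bigr)$$
at $m$. In the stated range the two removed factors cancel, and the sum is $\lfloor m/2+t\rfloor+\lfloor m/2-t\rfloor=m-1$. The formula with the upper signs holds for all $l\ge1$. It gives $H(m)-2H(\frac m{p+1})$ for $R_{pqm}$, and $H(\frac{pm}{p-1})-2H(\frac m{p-1})+H(\frac m{p(p-1)})=m$ for $R_{rm}$.
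\end{proof}

We rescale $F$ around its $\nu$th term by setting
$$\varphi_\nu(\sigma,Y)=\frac{F(\sigma,X)}{g_\nu X^\nu}=\sum_I\pm\frac{D_I}{g_\nu R_\nu^{|I|-\nu}}\,Y^{|I|-\nu},\qquad Y=XR_\nu(\sigma).$$
For $\mu\ge1$, call $(\sigma,\nu)$ \emph{$(\mu,\varepsilon)$-tame} if $v(\sigma-x)\le\mu+\varepsilon|x-x_\nu|$ for every weight $x$.

\begin{lemma}\label{bounded}
Let $\mu\ge1$. If $v(\sigma-x)\le\mu+|x-x_\nu|/8$ for all $x\in\X_\nu$, then
$$v(\varphi_\nu(\sigma,Y))\ge-C(\mu+|v(Y)|)^2.$$
\end{lemma}

\begin{proof}
Let $n$ be a multiple of $p$ nearest to $\nu/r$. By Lemma~\ref{unit} and (\ref{jump}), we have $\deg R_\nu=\rho_n+O(1)$ and $\deg g_\nu=\Lambda_n+(\nu-rn)\rho_n+O(1)$. Let $2\delta(i)$ be the length of the span of $i$. The displaced indices differ from $I\triangle I_n$ in $O(1)$ elements, and their number is at least $\bigl||I|-\nu\bigr|-r$. By (\ref{principal}), the coefficient attached to $I$ has
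$$v_1\ge\sum_{i\text{ displaced}}\bigl(\tfrac56\delta(i)-C\bigr)-C.$$
By Lemma~\ref{poles} and (\ref{sum}), evaluation at $\sigma$ costs at most $2(2\delta/36+\mu+2\delta/8)$ for each displaced index. So the term attached to $I$ has valuation at least
$$\sum_{i\text{ displaced}}\bigl(\tfrac15\delta(i)-C(\mu+|v(Y)|)\bigr)-C(1+|v(Y)|).$$
Only $O(1+t)$ indices have $\delta(i)\le t$, and the bound follows.
\end{proof}

Call a positive multiple $n$ of $p$ \emph{good} for $\sigma$ if $2n\notin\X$ and, for both signs, the sum
$$\sum_{x\in\X_{rn},\ 0\le\pm(x-2n)\le D}v(\sigma-x)$$
vanishes for $D\le5$ and is at most $D/6$ for $D\ge7$.

\begin{lemma}\label{good}
If $n$ is good for $\sigma$, then $\varphi_{rn}(\sigma,Y)$ has integral coefficients. Its reduction is nonzero, involves only the $Y^s$ with $|s|\le r$, and depends only on the residue class of $\sigma$.
\end{lemma}

\begin{proof}
By (\ref{principal}) and Lemma~\ref{poles}, a displaced index with $a(i)=a$ contributes at least $5a/6$ if $a\le2$. It contributes at least $5a/6-(2a+1)/3>0$ if $a\ge3$. So all terms are integral, and only those with $I_{n-1}\subset I\subset I_{n+1}$ survive reduction. These have poles only at weights $2n\pm1$, which are outside the residue class of $\sigma$. It remains to prove that the reduction is nonzero.

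Write the matrix of $U$ on $I_{n+1}$ as $\mat ABCD$, with $A$ indexed by $I_n$. Consider its principal pivot transform $\mat{A^{-1}}{-A^{-1}B}{CA^{-1}}{D-CA^{-1}B}$, and let $M=(M_{ij})_{i,j=1,2}$ be the part in degrees $n-1$ and $n$. The principal minor of $M$ on a set $S$ is $D_{I_n\triangle S}/D_{I_n}$ (see \cite{Ts}). By Lemma~\ref{unit}, the surviving terms add up to a unit times
$$\det\begin{pmatrix}1-RM_{11}/Y&-RM_{12}/Y\\-YM_{21}/R&1-YM_{22}/R\end{pmatrix},\qquad R=R_{rn}.$$
The entries of $M$ are ratios $\pm D_{I,J}/D_{I_n}$. For $M_{11}$ one deletes a row and a column from $I_n$, and for $M_{22}$ one adds a row and a column. For $M_{21}$ one moves a row from degree $n-1$ to degree $n$, and for $M_{12}$ one moves a column. By (\ref{general}) with $\theta=1$ and Lemma~\ref{poles}, the matrices $RM_{11}$ and $M_{22}/R$ are integral at $\sigma$, and $v(M_{21})\ge1$.

For the minors in $M_{12}$, the cardinality in (\ref{corank}) is the same as for $I=J=I_n$ at every $x\in\X_{rn}$, since $x\ne2n$. So $M_{12}$ has no poles, and (\ref{general}) with $\theta=1/2$ gives $v(M_{12})\ge-1/2$. Since $v(M_{12})+v(M_{21})>0$, the determinant has the same reduction as $\det(1-RM_{11}/Y)\det(1-YM_{22}/R)$. This is nonzero.
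\end{proof}

\begin{lemma}\label{exist}
Let $\sigma\in\Z_p$, let $(\sigma,\nu)$ be $(\mu,1/50)$-tame, and let $\nu/\mu$ be large. Then on each side of $\nu$ there is an $rn=\nu+O(\mu)$ with $n$ good for $\sigma$.
\end{lemma}

\begin{proof}
Let $P=(p-1)p^s$ be minimal with $P\ge1000\mu+100p$. Choose $x_*\in\X$ congruent to $\sigma$ modulo $p^s$. On the prescribed side of $x_\nu$, choose $z\equiv x_*+P/2\pmod P$ with $2p<|z-x_\nu|\le P+2p$. Two consecutive multiples of $2p$ lie within $2p$ of $z$, and one of them, say $2n$, is not in $\X$.

For $1\le t\le s$, the weights with $v(\sigma-x)\ge t$ differ from $z$ by odd multiples of $(p-1)p^t/2$. Their distance from $2n$ is thus at least $p(p-5)/2\ge7$. At most $2(D+2p)/((p-1)p^t)$ of them lie within $D$ of $2n$ on a given side. So for $7\le D<P/2-2p$, the sum defining goodness is at most $2(D+2p)/(p-1)^2\le D/6$. For larger $D$ we have $|2n-x_\nu|\le3D$, and (\ref{sum}) bounds the sum by $D/36+\mu+4D/50\le D/6$.
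\end{proof}

\begin{lemma}\label{rouche}
Let $\mu$ be large and $E=\mu^3$. Let $\sigma\in\Z_p$ and $\nu\ge\mu^2$, and suppose that $(\sigma,\nu)$ is $(\mu,1/100)$-tame. Suppose also that at most one of the jumps with $|i-\nu|\le\mu^2$ has valuation greater than $3\mu$. Let $\varphi$ be $\varphi_\nu(\sigma,\cdot)$ or $\varphi_{\nu-1}(\sigma,\cdot)$.

Then on the circles $v(Y)=\tau$ with $|\tau|\le2E$, the dominant terms of $\varphi$ have degree $O(E)$, and $\varphi$ has valuation $O(E^2)$. The latter bound also holds on the circles $v(Y/\beta-1)=\tau'$ with $|v(\beta)|\le2E$ and $0\le\tau'\le E$.
\end{lemma}

In particular, errors of valuation at least $E^3$ are negligible for Rouch\'e's theorem on all these circles.

\begin{proof}
Let $u(\tau)$ be the valuation of $\varphi$ on $v(Y)=\tau$. This function is concave, and is at least $-CE^2$ on $[-4E,4E]$ by Lemma~\ref{bounded}. Choose a good $n$ by Lemma~\ref{exist}, on the side which avoids the exceptional jump. The $O(\mu)$ intervening jumps have valuation $O(\mu)$. So the circle $v(XR_{rn})=0$ is $v(Y)=\tau_0$ with $\tau_0=O(\mu^2)$, and $u(\tau_0)=O(\mu^3)$ by Lemma~\ref{good}.

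By concavity $u=O(E^2)$ on $[-3E,3E]$, and its slopes on $[-2E,2E]$ are $O(E)$. Thus $\varphi$ has $O(E)$ zeros with $|v(Y)|\le2E$, which gives the last assertion.
\end{proof}

\section{Folding}

Fix a weight $m$ and put $\nu_0=rm/2$. For $1\le l\le(p-1)qm/2$ define
$$A_l=XR_{\nu_0+l-1},\qquad B_l=\frac{\lambda_l}{XR_{\nu_0-l}},\qquad Y_l=A_l-B_l,$$
where $\lambda_l=p^{1-m}(R_{\nu_0+l-1}R_{\nu_0-l})(m)$. By Lemma~\ref{duality}, $\lambda_l\in\Z_p^\times$. Both $A_l$ and $B_l$ have simple poles at $\sigma=m$, where $A_l/B_l$ takes the value $p^{m-1}X^2$.

Let $\ell$ be large, with $\ell+1\le(p-1)qm/2$, and put
$$t=\lceil\ell^{1/2}\rceil,\qquad\sigma'=m+p^t,\qquad\nu'=\nu_0+\ell,\qquad\mu'=(\log\ell)^2,\qquad E=\mu'^3 .$$
Let $\D$ be the disc $v(\sigma-m)\ge\lceil\ell^{1/5}\rceil$. Call a weight $x$ \emph{distant} if $x\in\D$, $x\ne m$ and $x\le pm$. Such a weight has $|x-m|\ge p^{\ell^{1/5}}$. Define
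$$\U=\{\sigma\ne m:\ v(\sigma-m)\ge t,\text{ and }v(\sigma-x)\le|x-m|/40\text{ for all distant }x\}.$$
Every weight $x\ne m$ satisfies
\begin{equation}\label{prime}
v(\sigma'-x)\le\log_p(2|x-m|),
\end{equation}
because $\sigma'$ is an integer outside $\X$. Hence $\sigma'\in\U$, and $(\sigma',\nu')$ is $(\mu',1/100)$-tame.

In fact \emph{Lemma~\ref{rouche} applies to $(\sigma',\nu')$}. To see this, suppose that two jumps $i_1\ne i_2$ within $\mu'^2$ of $\nu'$ have valuation greater than $3\mu'$. Their numerators then involve weights $x,x'$ congruent to $m$ modulo $p^{\mu'}$. If these come from the same product in (\ref{jump}), consider $x-x'$. Otherwise we may assume $qx=i_1$ and $pqx'=i_2$, and we consider
$$(x-m)+p(x'-m)=(i_1+i_2-2\nu_0)/q.$$
Either way we obtain a nonzero integer of size $O(\ell)$ and valuation at least $\mu'$, which is impossible.

\begin{theorem}\label{fold}
Let $\sigma\in\U$ and $l\in\{\ell,\ell+1\}$. The zeros of $Y_1,\dots,Y_{l-1}$ lie in the region $v(Y_l)>2E$. In the region $|v(Y_l)|\le2E$ we have
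$$\frac{F(\sigma,X)}{g_{\nu_0}X^{\nu_0}\,Y_1\cdots Y_{l-1}}\equiv\varphi_{\nu_0+l-1}\bigl(\sigma',Y_l(\sigma,X)\bigr)\mod p^{\ell^{1/3}}.$$
\end{theorem}

\begin{proof}
Call the left side $\Psi$. We show that it extends over $\sigma=m$ when $Y_l$ is held fixed, and then apply the Schwarz lemma. Write $M=v(\sigma-m)$ and $c=1/(2r)$.

\medskip
\emph{Step 1: comparison of the $Y_i$.} Let $\sigma\in\D$ and $i\le l$. Put $f^+=A_l/A_i$ and $f^-=B_l/B_i$. These are rational functions of $\sigma$ which agree at $m$. Their poles are weights $x\ne m$ with $x-m=O(\ell)$, so they lie outside $\D$. By (\ref{ratio}) and the Schwarz lemma,
\begin{gather}
v(f^\pm)\ge c(l-i)-O(\log\ell),\qquad v(A_iB_i)\ge2ci-2M-O(1),\label{f1}\\
v\bigl(f^\pm(\sigma)-f^+(m)\bigr)\ge c(l-i)+M-O(\ell^{1/5}).\label{f2}
\end{gather}
The smaller $Z_i$ of $A_i$ and $B_i$ thus has $v(Z_i)\ge ci-M-O(1)$. We have the identities
$$Y_l=f^+Y_i+(f^+-f^-)B_i=f^-Y_i+(f^+-f^-)A_i.$$
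So at every point, for at least one sign,
\begin{equation}\label{compare}
Y_l\equiv f^\pm Y_i\mod p^{c\ell/2}.
\end{equation}
This proves the first assertion. When $|v(Y_l)|\le2E$ it also gives
\begin{equation}\label{Yi}
v(Y_i)\le O(E)-c(l-i),\qquad v(Z_i/Y_i)\ge c\ell/2-M.
\end{equation}

\emph{Step 2: a bound for $\Psi$.} Let $\V$ be the complement in $\D$ of the holes $v(\sigma-x)>|x-m|/20$, for $x$ distant. It contains $m$ and $\U$. With a unit $\lambda$, we have
\begin{equation}\label{two}
\Psi=\varphi_{\nu_0+l-1}(\sigma,A_l)\prod_{i<l}\frac{A_i}{Y_i}
=\lambda B_l\,\varphi_{\nu_0-l}(\sigma,\lambda_l/B_l)\prod_{i<l}\frac{B_i}{Y_i}.
\end{equation}
Let $\sigma\in\V\setminus\{m\}$ and $|v(Y_l)|\le2E$. The larger of $A_l$ and $B_l$ has valuation $O(M)$, and we use the corresponding expression. Lemma~\ref{bounded} applies with $\mu=M$. By (\ref{Yi}), the product has valuation at least $-\ell\max(0,M-c\ell/2)$. Hence
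$$v(\Psi)\ge-CM^2.$$

\emph{Step 3: regularity at $m$.} For $\sigma\in\V\setminus\{m\}$ the map $X\mapsto Y=Y_l$ is a finite double cover $\mathbf G_m\to\mathbf A^1$. So we may write
$$\Psi=\Psi^0(\sigma,Y)+\Psi^1(\sigma,Y)\,S,\qquad S=A_l+B_l,\quad S^2=Y^2+4A_lB_l,$$
with $\Psi^0,\Psi^1$ analytic for $|v(Y)|\le2E$. Gauss norms are multiplicative. So on each circle in $Y$, both $|\Psi^0|$ and $|\Psi^1|\max(|Y|,|A_lB_l|^{1/2})$ are at most $\sup|\Psi|$.

As $\sigma\to m$ with $Y$ bounded, we have $X=\pm p^{(1-m)/2}+O(\sigma-m)$, where in this paragraph constants may depend on $m$. By Lemma~\ref{classical}, $F/g_{\nu_0}$ remains bounded. By (\ref{Yi}), so does $\Psi$. Since $A_lB_l$ has a double pole at $m$, both $\Psi^0$ and $\Psi^1/(\sigma-m)$ extend analytically over~$\V$.

\medskip
\emph{Step 4: near constancy.} Fix $Y$, and let $f(\sigma)$ be either of these two functions. Then $v(f)\ge-CM^2$. Take the Mittag-Leffler decomposition $f=f_0+\sum f_x$, where $f_0$ is analytic on $\D$ and $f_x$ is the polar part in a maximal hole with centre $x$. Each part is bounded by the Gauss norm of $f$ on the corresponding boundary circle.

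Thus $v(f_0)\ge-C\ell^{2/5}$ on $\D$. Put $h=|x-m|$. On the boundary of the hole at $x$ we have $M\le\log_ph$. So on $\U\cup\{m\}$,
$$v(f_x)\ge h/20-h/40-C(\log h)^2\ge\ell.$$
Consequently $v(f)\ge-C\ell^{2/5}$ and $v(f-f(m))\ge t-C\ell^{2/5}$ on $\U$. Also $v((\sigma-m)S)\ge t-2E$ there, by (\ref{f1}). With $\psi(Y)=\Psi^0(m,Y)$, we conclude that
$$\Psi\equiv\psi(Y_l)\mod p^{t/2}\qquad(\sigma\in\U).$$

\emph{Step 5: identification of $\psi$.} Take $\sigma=\sigma'$ and $|v(A_l)|\le2E$. By (\ref{f1}), $v(B_i/A_i)\ge c\ell$ for all $i\le l$. So $A_i/Y_i\equiv1\bmod p^{c\ell}$. Since $v(\psi)\ge-C\ell^{2/5}$, the first expression in (\ref{two}) gives $\psi(A_l)\equiv\varphi_{\nu_0+l-1}(\sigma',A_l)\bmod p^{t/2}$.
\end{proof}

Write $\#_\sigma\{\cdots\}$ for the number of zeros of $F(\sigma,\cdot)$ satisfying a condition.

\begin{cor}\label{count}
Let $\sigma\in\U$, $l\in\{\ell,\ell+1\}$, $|\tau|\le E$ and $|v(\beta)|\le E$. Then
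\begin{align*}
\#_\sigma\{v(Y_l/\beta-1)>E\}&=2\,\#_{\sigma'}\{v(A_l/\beta-1)>E\},\\
\#_\sigma\{v(Y_l)\ge\tau\}&=2\,\#_{\sigma'}\{v(A_l)\ge\tau\}-2\nu_0=O(\ell).
\end{align*}
The second line also holds with strict inequalities.
\end{cor}

\begin{proof}
Take norms along $X\mapsto Y_l$. By Theorem~\ref{fold} and Lemma~\ref{rouche}, the norm of $\Psi$ is $\varphi_{\nu_0+l-1}(\sigma',Y)^2$ up to a negligible error. The norm of $X$ is constant. The norm of each $Y_i$ with $i<l$ is quadratic, with both zeros in $v(Y)>2E$. Now compare the dominant terms on the boundary circles.
\end{proof}

\section{Packets of zeros}

Let $\sigma\in\Z_p\setminus\X$. A \emph{packet of depth $E$ at $(\sigma,\nu)$} is a region of one of the following two kinds.
\begin{enumerate}
\item[(a)] The union of the discs $v(X/\beta'-1)>E$, where $\beta'$ runs over the $L$-conjugates of some $\beta\in\Qbar_p^\times$ with $v(\beta R_{\nu-1})\le0\le v(\beta R_\nu)$.
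\item[(b)] The annulus $v(XR_{\nu-1})<-E$, $v(XR_\nu)>E$.
\end{enumerate}
Its \emph{size} is the number of zeros of $F(\sigma,\cdot)$ in it.

\begin{lemma}\label{crude}
A packet at a $(\mu,1/50)$-tame pair has size $O(\mu)$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{exist} at $\nu\pm C\mu$. By (\ref{ratio}), we obtain good $n_\pm=\nu/r+O(\mu)$ such that $v(XR_{rn_-})<0<v(XR_{rn_+})$ on the packet. By Lemma~\ref{good}, the size is at most $r(n_+-n_-+2)$. If $\nu=O(\mu)$, we need only $n_+$.
\end{proof}

Let $\mathcal N(\mu_0)$ be the largest size of a packet of depth $\mu^3$ at a $(\mu,1/100)$-tame pair with $\nu\ge\mu^2$, as $\mu$ ranges over $[1,\mu_0]$.

\begin{lemma}\label{recursion}
We have $\mathcal N(\mu)=O(2^{\log^*\mu})$.
\end{lemma}

\begin{proof}
The map $\mu\mapsto(\log\mu)^3$ reaches a bounded range in $\log^*\mu+O(1)$ steps. So it suffices to show that, for large $\mu$, a packet as above has size at most $\max\bigl(C,\,2\mathcal N((\log\mu)^3)\bigr)$. Fix a large constant $\ell_0$, and a point $X_0\in\Qbar_p$ of the packet.

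\medskip
\emph{Choice of $m$.} Let $m$ be a weight maximising $v(\sigma-m)-|m-x_\nu|/50$, and put $M=v(\sigma-m)$. Some weight lies within $p$ of $x_\nu$, so $|m-x_\nu|\le50M+p$. Tameness then gives $M\le2\mu+1$. If $M<\ell_0$, the pair is $(\ell_0,1/50)$-tame and Lemma~\ref{crude} bounds the size. So assume $M\ge\ell_0$.

Every weight $x$ satisfies $v(\sigma-x)\le M+|x-m|/50$. Since $\min(M,v(\sigma-x))\le v(x-m)$, we also have
\begin{equation}\label{far}
v(\sigma-x)\le v(x-m)+|x-m|/50 .
\end{equation}

\emph{Choice of $\ell$.} By (\ref{ratio}), both $A_l(X_0)$ and $B_l(X_0)$ are integral once $l\ge CM$. These functions are defined for all $l=O(\mu)$, since $\nu\ge\mu^2$. If $v(Y_{\ell_0}(X_0))\ge0$, put $\ell=\ell_0$. Otherwise choose $\ell$ with $\ell_0\le\ell\le CM$ and
\begin{equation}\label{cross}
v(Y_\ell(X_0))<0\le v(Y_{\ell+1}(X_0)).
\end{equation}
Here $C$ is independent of $\ell_0$. So in both cases $M\ge\lceil\ell^{1/2}\rceil$, and $\sigma\in\U$ by (\ref{far}). We use the notation of the previous section. In particular $E=(\log\ell)^6<\mu^2/2$ and $\mu'\le(\log\mu)^3$.

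\medskip
\emph{Claim.} Let $l\le\ell+1$. On the component of the packet containing $X_0$, either $v(Y_l)<-\mu^2$ throughout, or $Y_l$ is constant modulo $p^{\mu^2}$.

\smallskip
\emph{Proof of claim.} We have $v(A_lB_l)\ge-O(\mu)$ by (\ref{f1}). So if one of $A_l,B_l$ has valuation less than $-\mu^2$, it dominates $Y_l$. In case (a), each of $A_l,B_l$ varies by a factor congruent to $1$ modulo $p^{\mu^3}$. In case (b), by (\ref{ratio}), each has valuation either at least $\mu^3-O(\mu)$ throughout, or at most $-\mu^3+O(\mu)$ throughout. The claim follows.

\medskip
The $Y_l$ have coefficients in $\Q_p$, so the other components have conjugate images. If $v(Y_{\ell_0}(X_0))\ge0$, the packet lies in $v(Y_{\ell_0})\ge0$, and has bounded size by Corollary~\ref{count}.

Now assume (\ref{cross}). Let $f^+=A_{\ell+1}/A_\ell$ and $f^-=B_{\ell+1}/B_\ell$. By (\ref{f2}), the numbers $f^+(\sigma)$, $f^-(\sigma)$ and $f^+(\sigma')$ are congruent modulo $p^{t/2}$. Note that $A_\ell=XR_{\nu'-1}$ and $A_{\ell+1}=XR_{\nu'}$. There are two cases.

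Suppose first that $|v(Y_l(X_0))|\le E$ for some $l\in\{\ell,\ell+1\}$. Define $\beta$ by $A_l(\sigma',\beta)=Y_l(\sigma,X_0)$. From (\ref{compare}), (\ref{cross}) and the congruences just noted, we get $v(A_\ell)\le0\le v(A_{\ell+1})$ at $(\sigma',\beta)$. So $\beta$ defines a packet of kind (a) and depth $E$ at $(\sigma',\nu')$. By the claim and Corollary~\ref{count}, it is at least half as large as ours.

Otherwise our packet lies in the region $v(Y_\ell)<-E$, $v(Y_{\ell+1})>E$. By (\ref{compare}), one of the three congruent numbers has valuation greater than $2E$, and hence all do. Therefore $v(Y_\ell)\ge-E$ implies $v(Y_{\ell+1})>E$, and likewise for $A_\ell,A_{\ell+1}$ at $\sigma'$. The number of zeros in the region is thus
$$\#_\sigma\{v(Y_{\ell+1})>E\}-\#_\sigma\{v(Y_\ell)\ge-E\}.$$
By Corollary~\ref{count}, this is twice the size of the packet of kind (b) and depth $E$ at $(\sigma',\nu')$.

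In both cases the size of our packet is at most $2\mathcal N(\mu')$.
\end{proof}

\noindent\textbf{Proof of Theorem~\ref{upper}.}
Let $f$ have character $\chi$ and large weight $k$. Choose $L$ and $Q$ by Lemma~\ref{cover}, and choose $\X$ to contain $x=k-1$. Put $d=[L(f):L]$. The $d$ conjugate systems of eigenvalues all occur in $S_k(N,\chi)$. So $T$ has at least $d$ eigenvalues, counted with multiplicity, that are conjugate to $a=\zeta a_p(f)$. Let $\beta$ be a root of $Z^2-aZ+p^x$ with $x/2\le v(\beta)\le x$.

Put $\sigma=x+p^{\lceil\sqrt x\rceil}$, $\mu=(\log x)^2$ and $E=\mu^3$. We shall find a packet of size at least $d$ at $\sigma$. Suppose that $pqx\le\nu=O(x)$. As in (\ref{prime}), the pair $(\sigma,\nu)$ is $(\mu,1/100)$-tame. The jump at $pqx$ has valuation at least $\sqrt x-O(\log x)$, and the other jumps near $\nu$ have valuation $O(\log x)$. So Lemma~\ref{rouche} applies. The disc of radius $p^{-\lceil\mu\rceil}$ about $x$ does not meet $\X_\nu$. Lemma~\ref{bounded} and the Schwarz lemma on this disc give
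\begin{equation}\label{move}
\varphi_\nu(x,Y)\equiv\varphi_\nu(\sigma,Y)\mod p^{E^3}\qquad(|v(Y)|\le2E).
\end{equation}
Put $s_\nu=v(R_\nu(x))=v(R_\nu(\sigma))$.

Suppose first that $v(\beta)\ge s_{pqx}-E$. Let $\nu\ge pqx$ be minimal with $s_\nu\ge v(\beta)$. Then $\nu=O(x)$ by (\ref{ratio}), and $s_\nu-v(\beta)\le E$. The point $X_0=R_\nu(x)/(\beta R_\nu(\sigma))$ satisfies $v(X_0R_{\nu-1})\le0\le v(X_0R_\nu)$ at $\sigma$. By Lemma~\ref{classical} and (\ref{move}), it defines a packet of kind (a), depth $E$ and size at least~$d$.

Suppose instead that $v(\beta)<s_{pqx}-E$, and put $\nu=pqx$. By Lemma~\ref{duality}, $x/2<s_\nu-E<x$. So Lemma~\ref{classical} gives
$$\#_x\{v(XR_\nu)>E\}\ge(p-1)qx+qx+d=\nu+d.$$
The same bound holds at $\sigma$ by (\ref{move}). On the circle $v(XR_{\nu-1})=-E$, the function $F(\sigma,X)/(g_\nu X^\nu)$ has valuation $O(E^2)$ by Lemma~\ref{rouche}. Its terms of positive degree have valuation at least $\sqrt x-O(E^2)$ there, by Lemma~\ref{bounded} on $|Y|=1$ and the size of the jump. Hence $\#_\sigma\{v(XR_{\nu-1})\ge-E\}\le\nu$. So the packet of kind (b) at $(\sigma,\nu)$ has size at least $d$.

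In either case $d\le\mathcal N(\mu)$. There are finitely many $\chi$, so the theorem follows from Lemma~\ref{recursion}. \qed

\section{Eigenforms of large degree}

Take $N=1$, $L=\Q_p$ and $x_0=1$, so that all weights in $\X$ are odd. We use two results of Coleman \cite{Col1,Col2}. First, there is a series $F^\flat(\sigma,X)$ over $\Q_p$, analytic on $v(\sigma)\ge0$ and entire in $X$, which at $x\in\X$ is the characteristic series of $U_p$ on overconvergent cusp forms of tame level $1$ with $k=x+1$. Second, such an eigenform of slope less than $x$ is classical.

The zeros of $F^\flat(x,\cdot)$ of slope less than $(x-1)/2$ therefore come from cusp forms of level $1$, and are zeros of $F$. As $x$ varies, these points are Zariski dense in the curve $F^\flat=0$. So \emph{every zero of $F^\flat$ is a zero of $F$}. In particular, if $\sigma$ moves in a connected affinoid and $F$ has no zeros above a fixed circle in a coordinate $Y$, then the number of zeros of $F^\flat$ above the disc that it bounds is constant.

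The next lemma is a form of a classical construction of irreducible polynomials; see \cite{Coh}.

\begin{lemma}\label{tower}
For any $y_0\in\F_p^\times$ there are $s_i\in\F_p^\times$ and $y_i\in\overline{\F}_p$ with $y_{i+1}^2-y_iy_{i+1}-s_i^2=0$ and $[\F_p(y_i):\F_p]=2^i$.
\end{lemma}

\begin{proof}
The squares in $\F_p$ are not stable under adding $y_0^2$. So we can choose $s_0$ with $y_0^2+4s_0^2$ a nonsquare. Put $s_{i+1}=s_i/2$. If $y_i^2+4s_i^2$ is a nonsquare in $\F_p(y_i)$, then $\F_p(y_{i+1})$ is a quadratic extension of $\F_p(y_i)$. The norm of $y_{i+1}^2+4s_{i+1}^2$ is $s_i^2(y_i^2+4s_i^2)$, so this element is again a nonsquare.
\end{proof}

\noindent\textbf{Proof of Theorem~\ref{lower}.}
Fix a large integer $e_0$. For $s$ sufficiently large, choose $n\in\X$ with $p^s\le n\le p^{s+1}$ and $(p+2)n\equiv p^{e_0}\pmod{p^s}$. The integer $p+2$ does not divide $(p-1)p^{e_0}$. Treating $|h|\le p^{s/2}$ and $|h|>p^{s/2}$ separately, we find for $h\in\Z$ that
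\begin{equation}\label{dioph}
v(n+h),\ v((p-1)n+h)\le2\log_p(1+|h|)+2e_0,
\end{equation}
unless the number in question is zero.

Call a point $\sigma$ of a disc $\B$ \emph{admissible} if $v(\sigma-x)\le|x-2n|/100$ for all weights $x\le2pn$ in $\B$. We construct a sequence $y_i$ as in Lemma~\ref{tower}, and discs $\B_i$ with integer centres and radii $p^{-e_i}$, where $e_i<e_{i+1}\le p^{3e_i}$, such that:
\begin{enumerate}
\item[(1)] every weight $x\in\B_i$ has $|x-2n|\ge e_i^2$;
\item[(2)] for every admissible integer $\sigma\in\B_i$, the series $F^\flat(\sigma,\cdot)$ has a zero at which $XR_{rn}$ reduces to $y_i$.
\end{enumerate}
The construction continues as long as $p^{e_i}\le\sqrt n$.

\medskip
\emph{The first disc.} Let $\B_0$ be $v(\sigma)\ge e_0$. It contains $2n\notin\X$, so (1) holds. The points of $\B_0$ which satisfy the admissibility inequalities for $x\in\X_{rn}\cap\B_0$ form a connected affinoid. This contains $n$, by (\ref{dioph}). The integer $n$ is good for each of its points. Indeed, the sum in question is at most $v(D!)$ for integers $D<p^{e_0}$, and at most $D/36+D/100$ for larger $D$, by (\ref{sum}). So $\varphi_{rn}$ has a constant nonzero reduction on this affinoid, by Lemma~\ref{good}.

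The critical Eisenstein series with $k=n+1$ is an overconvergent cusp form with $U_p$-eigenvalue $p^n$. It gives a zero of $F^\flat(n,\cdot)$ at which $Y=XR_{rn}$ lies in $\Z_p^\times$, by Lemma~\ref{duality}. Let $y_0$ be the reduction of this value. Over our affinoid, $F$ has no zeros on a circle just inside the residue disc of $y_0$. This proves (2).

\medskip
\emph{The inductive step.} Choose a weight $m\in\B_i$ with $p^{e_i+1}\le2n-m\le2p^{e_i+1}$. Apply the folding construction with $\ell=rn-\nu_0+1$, so that $A_\ell=XR_{rn}$. By (\ref{prime}) and (1), $\sigma'$ is admissible in $\B_i$. So $F^\flat(\sigma',\cdot)$ has a zero at which $A_\ell$, and hence $Y_\ell$, reduces to $y_i$.

By Theorem~\ref{fold} and Lemma~\ref{rouche}, $F$ has no zeros over $\U$ with $Y_\ell$ on a circle just inside the residue disc of $y_i$. The set $\U$ is an increasing union of connected affinoids. So for every $\sigma\in\U$, the series $F^\flat(\sigma,\cdot)$ has a zero at which $Y_\ell$ reduces to $y_i$.

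Consider the rational function $G(\sigma)=(\sigma-m)^2A_\ell B_\ell$. Since $m$ is odd, the definition of $\lambda_\ell$ shows that $G(m)=b^2$ with $b\in\Q_p^\times$. By (\ref{jump}), $G$ has $O(\ell)$ zeros and poles $x$. For a pole, $x-m=O(\ell)$. For a zero, either $x-m$ or $p(m-x)$ equals $(p-1)n+O(\ell)$. So $v(x-m)=O(\log\ell)$ in all cases, by (\ref{dioph}). Together with (\ref{f1}), this gives
$$c\ell-O(1)\le v(b)=O(\ell\log\ell).$$
Lift $s_i$ to $\Z_p^\times$, put $e_{i+1}=v(b)+1\le\ell^2\le p^{3e_i}$, and let
$$\B_{i+1}=\{\sigma:v(\sigma-m-b/s_i)\ge e_{i+1}\}.$$
On this disc $G/G(m)$ reduces to $1$, so $A_\ell B_\ell$ reduces to $s_i^2$. The weights in it have $|x-m|\ge p^{v(b)}$, which gives (1).

An admissible $\sigma\in\B_{i+1}$ lies in $\U$. For distant $x\in\B_{i+1}$ the required inequality follows from admissibility, and for the other distant $x$ we have $v(\sigma-x)<\ell^2\le|x-m|/40$. At the zero found above, $A_\ell$ therefore reduces to a root of $Z^2-y_iZ-s_i^2$. If $\sigma$ is an integer, then both roots occur, by Galois conjugation. This proves (2).

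\medskip
\emph{Conclusion.} Let $j$ be maximal with $p^{e_j}\le\sqrt n$. Then $j\ge\log^*n-O(1)$. Choose an even integer $\sigma_0\in\B_j$ with $|\sigma_0-2n|\le2p^{e_j}$. It is admissible, by (1) and the bound $v(\sigma_0-x)\le\log_p|\sigma_0-x|$. Choose a weight $\sigma\equiv\sigma_0\pmod{p^{2s}}$ with $p^{2s}\le\sigma\le p^{2s+1}$. For all weights $x\le2pn$ we have $v(\sigma-x)=v(\sigma_0-x)$, so $\sigma$ is admissible too.

The zero given by (2) has slope $v(R_{rn}(\sigma))=O(n\log n)<(\sigma-1)/2$. It is thus the inverse of a root $\alpha$ of $Z^2-a_p(f)Z+p^\sigma$, for an eigenform $f$ of level $1$ with $k=\sigma+1$. The two roots have different valuations, so $\alpha\in\Q_p(f)$. The residue field of $\Q_p(f)$ therefore contains $y_j$, and has degree at least $2^j$. Since $k\le p^{2s+1}+1$ and $s$ is any sufficiently large integer, the theorem follows. \qed

\end{document}
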